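\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{latexsym,amsmath,amssymb}

\newenvironment{proof}{\noindent{\textbf{Proof:}}\rm}{\hfill $\Box$\medskip}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cut}{\mathrm{cut}}

\begin{document}

\title{Preemptive Deadline Scheduling on Parallel Machines\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $n$ jobs with release times, deadlines, and processing times, we study the
problem of scheduling them preemptively on $m$ identical machines. Horn reduced
this problem in 1974 to a maximum flow in a network with $\Theta(n^2)$ arcs. His
reduction still gives the best known time bounds, which are $O(n^3)$ and, for
integer data at most $U$, $n^{2+o(1)}\log U$. We present a deterministic
$n^{1+o(1)}\log U$ time algorithm that finds either a schedule or a set of jobs
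proving that none exists. For polynomially bounded data, this is optimal up to the
$n^{o(1)}$ factor. We also minimize the number of machines and the total weighted
late work in $n^{1+o(1)}\log U$ time, and the maximum lateness and the energy of
speed-scalable machines in $n^{1+o(1)}\log^2 U$ time. All these algorithms are
exact, and the previous ones take at least quadratic time. Our main tool is a
network of almost-linear size that approximates all possible improvements of a
schedule with few preemptions.
\end{abstract}

\section{Introduction}

Given $n$ jobs, each of which must receive a prescribed amount of processing
within its own time window, we ask whether $m$ identical machines can complete all
of them when jobs may be interrupted and moved between machines. This is a
textbook application of network flows. Maximum flows can now be computed in
almost-linear time, but the network for this problem has quadratic size. In this
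paper we avoid that network and solve the scheduling problem itself, and its
standard optimization versions, in almost-linear time.

\subsection{Problem Definitions}

Let $J$ be a set of $n$ jobs. Job $j$ has a {\em processing time} $p_j\geq 1$ and
a nonempty {\em window} $[r_j,d_j)$, where $r_j$ is its release time and $d_j$ is
its deadline. These numbers are integers in $[0,U]$, with $U\geq 2$. There are
$m\leq n$ identical machines. At any moment a machine processes at most one job,
and a job uses at most one machine. A job may be interrupted at any moment and
resumed on any machine. The {\em decision version} asks whether every job $j$ can
be processed for $p_j$ time units inside its window, and for such a schedule if
there is one.

In the {\em optimization version}, denoted by
$P\,|\,r_j,\mathrm{pmtn}\,|\,L_{\max}$, we seek the smallest real number $L$ for
which the deadlines $d_j+L$ can be met.

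We also consider two problems whose objective is a sum over the jobs. In the
{\em min-energy} problem, job $j$ has an integer amount of work $w_j\in[1,U]$ in
place of a processing time, and each machine may vary its speed. Running at speed
$s$ takes power $P(s)$, where $P$ is convex and nondecreasing and $P(0)=0$. All
work must be done inside the windows with the least total energy. In the
{\em late work} problem, job $j$ has a weight $\omega_j\geq 0$ and may receive any
amount $x_j\leq p_j$ of processing inside its window. The goal is to minimize
$\sum_j\omega_j(p_j-x_j)$.

Arithmetic on integers of $O(\log(nU))$ bits takes constant time in our model.

\subsection{Applications in Real-Time and Energy-Aware Computing}

The decision version is the exact test of whether a known workload fits on a
multiprocessor. It is also the benchmark for more restricted schedules, such as
those without migration; a recent example is \cite{MZ}. The late work problem
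models imprecise computation, in which a task that is cut short still returns a
result of lower quality \cite{SSS18}. The min-energy problem models processors
that save energy by lowering their frequency \cite{AAG}.

\subsection{Previous Work and Our Results}

For the decision version, Horn \cite{Horn} cut the time axis at all release times
and deadlines and joined each job to each resulting interval in its window. A
maximum flow in this network distributes the processing among the intervals, and
McNaughton's rule \cite{McN} schedules each interval. The network has $O(n)$
vertices and $\Theta(n^2)$ arcs in the worst case. This gives the bound $O(n^3)$
that is standard in the scheduling literature (see \cite{LS,SSS18}), and the bound
$n^{2+o(1)}\log U$ with the flow algorithms of Chen {\em et al.}~\cite{CKL} and
van den Brand {\em et al.}~\cite{BCK}. Near-linear algorithms have long been known
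for special cases: one machine \cite{Horn}, a common release time \cite{Sahni},
and unit jobs \cite{Fred}. We know of no earlier subquadratic algorithm for the
general case, even for polynomially bounded $U$. We solve it deterministically in
$n^{1+o(1)}\log U$ time. Unlike the $O(n^3)$ bound, our bounds are not strongly
polynomial.

For the optimization version, Labetoulle {\em et al.}~\cite{LLLR} obtained
$O(n^3\min\{n^2,\log(nU)\})$ time by solving Horn's network repeatedly. Our bound
is $n^{1+o(1)}\log^2U$.

For the min-energy problem, flow-based algorithms were given by Albers {\em et
al.}~\cite{AAG} and Angel {\em et al.}~\cite{ABKL}, and Shioura {\em et
al.}~\cite{SSS17} reduced the time to $O(n^3)$. The late work problem can also be
solved in $O(n^3)$ time by parametric flows \cite{McC,SSS18}. These algorithms all
build Horn's network, so no faster flow routine can take them below quadratic
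time. Our bounds are $n^{1+o(1)}\log^2U$ and $n^{1+o(1)}\log U$, respectively.

Our main algorithm also allows windows that consist of several intervals. As a
by-product, feasibility on machines with $k$ distinct speeds can be decided in
$(kn)^{1+o(1)}\log U$ time. The network of Federgruen and Groenevelt \cite{FG} for
that problem has $\Theta(kn^2)$ arcs in the worst case.

The closest earlier work in technique is that of Axiotis {\em et al.}~\cite{AKM},
who minimize sums of submodular functions by repeatedly replacing the residual
problem with an approximating graph. We follow this outline. Their overhead is
polynomial in the number of variables of a summand, which can be $n$ here, so we
need a different graph. Sparse graphs for related sums were constructed by Veldt
{\em et al.}~\cite{VBK}, but they give approximate solutions. We use the maximum
flow algorithm of \cite{BCK}, the expanders of Guruswami {\em et al.}~\cite{GUV},
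and dynamic trees \cite{ST} as black boxes.

Section~\ref{sec:decision} solves the decision version.
Section~\ref{sec:optimization} treats the optimization version, and
Section~\ref{sec:sum} treats the min-energy and late work problems.

\section{The Decision Version}
\label{sec:decision}

In this section we solve a more general problem, which is needed in
Section~\ref{sec:sum}. In a {\em general instance}, job $j$ has a processing time
$p_j\geq0$ and a nonempty window $W_j$ that is a union of disjoint, nonadjacent
intervals. Each machine is available during one interval of its own. Let $m(t)$ be
the number of machines available at time $t$. The {\em size} $N$ of the instance
is the total number of intervals of the jobs and the machines, and we assume
$N\geq 2$. All data are integers in $[0,U]$. Time intervals are closed on the left
and open on the right, and $|X|$ is the total length of a set $X$ of times.

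\subsection{An Algorithm Overview}

A {\em schedule} $\sigma$ gives each job $j$ a finite union of intervals
$\sigma_j\subseteq W_j$ with $|\sigma_j|\leq p_j$, such that every time $t$ lies
in at most $m(t)$ of these sets. Thus a schedule need not complete its jobs. Its
{\em value} is $\val(\sigma)=\sum_{j\in J}|\sigma_j|$. Job $j$ {\em runs} during
$\sigma_j$ and {\em waits} during $W_j\setminus\sigma_j$. The maximal intervals of
the sets $\sigma_j$ are the {\em runs}, and $\sigma$ is {\em integral} if their
endpoints are integers. A {\em slot} is an interval $[t,t+1)$ with integer $t$.

For $S\subseteq J$, let $n_S(t)$ be the number of jobs of $S$ whose windows
contain $t$, and write $p(S)=\sum_{j\in S}p_j$; the same notation is used for
other vectors. Define
\[
f(S)=\int\min\{m(t),n_S(t)\}\,dt,\qquad \cut(S)=f(S)+p(J\setminus S).
\]
The jobs of $S$ receive at most $f(S)$ processing in any schedule. Hence
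\begin{equation}\label{eq:weak}
\val(\sigma)\leq\cut(S)\qquad\mbox{for every schedule $\sigma$ and every
$S\subseteq J$.}
\end{equation}
We will compute a pair for which equality holds.

It is convenient to represent idle time by jobs. For each machine, add a
{\em dummy job} whose window is the interval of that machine. The jobs of $J$ are
called {\em real}. Let $A$ be the set of all real and dummy jobs, so $|A|\leq N$.
A {\em padded schedule} is a schedule together with sets $\sigma_j\subseteq W_j$
for the dummy jobs, such that exactly $m(t)$ jobs of $A$ run at every time $t$.
Its value counts only the real jobs.

\begin{Lem}\label{lem:pad}
In $O((K+N)\log(K+N))$ time, a schedule with $K$ runs can be assigned to the
machines in at most $K+N$ pieces, and extended to a padded schedule with at most
$2(K+N)$ runs. Integrality is preserved.
\end{Lem}
\begin{proof}
Sweep the time axis and keep the set of available idle machines. A job takes a
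machine from this set when one of its runs begins, or when the interval of its
current machine ends. At each moment we first perform all releases and all changes
of availability, so a machine is always there to be taken. This creates at most
$K+N$ pieces. Let each dummy job run when its machine is available and idle. The
dummy jobs then have at most $K+2N$ runs.
\end{proof}

Each job is adjacent to a range of consecutive intervals in Horn's network, so one
may try to route its arcs through a segment tree. That does not work directly. The
capacity of the arc from a job to an interval is what keeps the job off two
machines at once, and this capacity is lost when arcs are merged.

Our algorithm instead maintains a padded schedule with $O(N)$ runs and improves it
in rounds. Any other padded schedule arises by letting running jobs hand time to
waiting jobs. We store the running and waiting intervals in a segment tree, and
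charge each such exchange to the lower of the two nodes involved. Up to $N$ jobs
may be eligible for the exchanges charged to a node. However, the number of these
exchanges {\em at one moment} is at most the number of intervals stored at the
node, and these numbers add up to $O(N\log N)$. We can therefore distribute the
eligible jobs among a few buckets and put capacities on the buckets.

Subsection~\ref{sub:model} builds this network and shows that its maximum flow is
at least the missing value. Subsection~\ref{sub:augment} turns a flow into a
schedule and keeps an $N^{-o(1)}$ fraction of the gain.
Subsection~\ref{sub:compress} brings the number of runs back to $O(N)$.

\subsection{The Exchange Network}
\label{sub:model}

The buckets come from the next lemma. It is a consequence of \cite{GUV}, and the
parameters are worked out in Appendix~\ref{app:buckets}.

\begin{Lem}\label{lem:buckets}
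There is an integer $\Delta=N^{o(1)}$ for which the following holds. Given an
integer $\mu\in[1,2N]$, we can compute in $N^{1+o(1)}$ time a set $B$ of at most
$\Delta\mu$ buckets, and for each $j\in A$ a nonempty set $\Gamma(j)\subseteq B$
of at most $\Delta$ buckets, with this property. For any amounts $y_j\in[0,1]$
with $\sum_{j\in A}y_j\leq\mu$, each $y_j$ can be divided among the buckets of
$\Gamma(j)$ so that no bucket receives more than $1$ in total.
\end{Lem}

For $0\leq i\leq\lceil\log_2N\rceil$, let $B_i$ and $\Gamma_i$ be given by
Lemma~\ref{lem:buckets} with $\mu=2^i$.

Let $\sigma$ be an integral padded schedule with at most $32N$ runs. The endpoints
of the runs and windows cut $[0,U)$ into $O(N)$ intervals. Let $T$ be a balanced
binary tree with these intervals as its leaves, in order. We identify a node $u$
with the union of the leaves below it. Fix an integer $H=O(\log N)$, depending
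only on $N$, such that every time lies in at most $H$ nodes.

The sets $\sigma_j$ and $W_j\setminus\sigma_j$, over all $j\in A$, have $O(N)$
maximal intervals. Split each of them into $O(\log N)$ disjoint nodes of $T$, as
in a segment tree. If node $v$ is obtained from $\sigma_j$ (resp.,
$W_j\setminus\sigma_j$), then $j$ has a {\em running} (resp., {\em waiting})
{\em fragment} at $v$. The fragments of $j$ partition $W_j$. Let $\mu(u)\leq N$ be
the number of jobs with a fragment at $u$. Then
\begin{equation}\label{eq:mu}
\sum_{u\in T}\mu(u)=O(N\log N).
\end{equation}
Node $u$ is {\em active} if $\mu(u)\geq1$, and in this case we put
$i(u)=\lceil\log_2\mu(u)\rceil$.

A triple $(v,i,c)$ with $v\in T$ and $c\in B_i$ is a {\em hub} if $v$ is active
and $i=i(v)$, or if $c\in\Gamma_i(j)$ for some job $j$ with a fragment at $v$. The
{\em parent} of a hub $(v,i,c)$ is the hub $(v',i,c)$ whose node $v'$ is the
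lowest possible proper ancestor of $v$, if there is such a hub. Thus the hubs form
a forest.

The {\em exchange network} $G_\sigma$ has a source, a sink, a vertex for each job
of $A$, a vertex for each active node, and two vertices $g^-$ and $g^+$ for each
hub $g$. There are four types of arcs. Only the stated capacities are finite.
\begin{enumerate}
\item There is an arc from the source to each dummy job, and an arc of capacity
$p_j-|\sigma_j|$ from each real job $j$ with $|\sigma_j|<p_j$ to the sink.
\item Suppose $j$ has a fragment at $v$. For every $i$ and every
$c\in\Gamma_i(j)$, there is an arc $j\to(v,i,c)^-$ if the fragment is running, and
an arc $(v,i,c)^+\to j$ if it is waiting.
\item For each hub $g$ with parent $h$, there are arcs $h^-\to g^-$ and
$g^+\to h^+$.
\item For each active node $u$ and each $c\in B_{i(u)}$, there are arcs
$(u,i(u),c)^-\to u$ and $u\to(u,i(u),c)^+$, both of capacity $|u|$.
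\end{enumerate}
Flow that leaves a job stands for time that it gives up, and flow that enters it
stands for time that it gains. The construction has the following property, for
every active node $u$ and every $c\in B_{i(u)}$.
\begin{itemize}
\item[$(*)$] Job $j$ can reach $(u,i(u),c)^-$ by arcs of types 2 and 3 if and only
if $c\in\Gamma_{i(u)}(j)$ and $j$ has a running fragment at $u$ or at an ancestor
of $u$. The vertex $(u,i(u),c)^+$ can reach $j$ by such arcs if and only if
$c\in\Gamma_{i(u)}(j)$ and $j$ has a waiting fragment at $u$ or at an ancestor of
$u$.
\end{itemize}

Since $|B_{i(u)}|\leq2\Delta\mu(u)$, it follows from (\ref{eq:mu}) that $G_\sigma$
has $O(\Delta N\log^2N)$ vertices and arcs. The parents of the hubs are found by a
depth-first traversal of $T$ with one stack for each pair $(i,c)$. Hence
$G_\sigma$ can be built in $N^{1+o(1)}$ time.

\begin{Lem}\label{lem:route}
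For every integral schedule $\tau$, the network $G_\sigma$ has a flow of value at
least $\val(\tau)-\val(\sigma)$.
\end{Lem}
\begin{proof}
Pad $\tau$ by Lemma~\ref{lem:pad}. In each slot, $\sigma$ and $\tau$ run equally
many jobs. So we can pair the jobs that run there only in $\sigma$ with those that
run there only in $\tau$. Let $(b,a)$ be such a pair. Then $b$ has a running
fragment and $a$ has a waiting fragment that contain the slot. The two nodes lie
on one root-to-leaf path. Charge the pair to the lower node, which is active.

Let $y^-(j,u)$ (resp., $y^+(j,u)$) be the number of slots in which $j$ is the
first (resp., second) member of a pair charged to $u$. Both numbers are at most
$|u|$. Every pair charged to $u$ contains a job with a fragment at $u$, and the
pairs of one slot are disjoint. Thus each slot charges at most $\mu(u)$ pairs to
$u$, and
\[
\sum_{j\in A}y^-(j,u)=\sum_{j\in A}y^+(j,u)\leq\mu(u)|u|\leq2^{i(u)}|u|.
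\]
Apply Lemma~\ref{lem:buckets} to the amounts $y^-(j,u)/|u|$. By $(*)$, all jobs
$j$ can simultaneously send $y^-(j,u)$ units to $u$, with at most $|u|$ units on
each arc that enters $u$. In the same way, $u$ can send $y^+(j,u)$ units to every
job $j$. Do this for all active nodes. The arcs shared by different nodes have
infinite capacity, so no capacity is exceeded.

The resulting flow is conserved at hubs and nodes, and the net inflow of job $j$
is $e_j=|\tau_j|-|\sigma_j|$. Decompose it into cycles and paths, where each path
goes from a job with $e_j<0$ to a job with $e_j>0$. The paths that end at real
jobs carry $\sum_{j\in J}\max\{e_j,0\}$ units, and those that start at real jobs
carry $\sum_{j\in J}\max\{-e_j,0\}$ units. Hence the paths from dummy jobs to real
jobs carry at least $\sum_{j\in J}e_j=\val(\tau)-\val(\sigma)$ units. Keep only
these paths, and extend them to the source and the sink. The arcs into the sink
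have enough capacity because $e_j\leq p_j-|\sigma_j|$.
\end{proof}

The network also yields the certificate of optimality.

\begin{Lem}\label{lem:cut}
Suppose the source cannot reach the sink in $G_\sigma$, and let $S$ be the set of
real jobs that can reach the sink. Then $\val(\sigma)=\cut(S)$.
\end{Lem}
\begin{proof}
Every real job $j\notin S$ has $|\sigma_j|=p_j$. So it suffices to show that at
least $\min\{m(t),n_S(t)\}$ jobs of $S$ run at each time $t$. If no job of $S$
waits at $t$, then $n_S(t)$ of them run. Otherwise let $a\in S$ wait at $t$, and
let $b\in A$ be any job that runs at $t$. Consider their fragments that contain
$t$, and let $u$ be the lower of the two nodes. The sets $\Gamma_{i(u)}(b)$ and
$\Gamma_{i(u)}(a)$ are nonempty, so by $(*)$ there is a path from $b$ through $u$
to $a$. Thus $b$ reaches the sink. It is therefore not a dummy job, and it belongs
to $S$. Hence $m(t)$ jobs of $S$ run at $t$.
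\end{proof}

\subsection{Turning a Flow into a Schedule}
\label{sub:augment}

We use the following result of \cite[Theorem 1.1]{BCK}: in a network with $E$ arcs
and integer capacities at most $E^{O(1)}$, an integer maximum flow can be computed
deterministically in $E^{1+o(1)}$ time. A standard scaling step makes it
applicable to $G_\sigma$.

\begin{Lem}\label{lem:half}
If the source can reach the sink, then an integer flow in $G_\sigma$ of at least
half the maximum value can be found in $N^{1+o(1)}$ time.
\end{Lem}
\begin{proof}
Let $E$ be the number of arcs. Find the largest $\beta$ such that the arcs of
capacity at least $\beta$ contain a path from the source to the sink, by binary
search over the capacities. The maximum flow value lies in $[\beta,E\beta]$, so
lowering all larger capacities to $E\beta$ does not change it. Round the
capacities down to multiples of $\delta=\max\{1,\lfloor\beta/(2E)\rfloor\}$. Each
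cut loses at most $E(\delta-1)\leq\beta/2$. In units of $\delta$ the capacities
are now at most $4E^2$, and we apply \cite{BCK}.
\end{proof}

We convert the flow in two stages. A {\em fractional schedule} gives each real job
$j$ a step function $\rho_j:[0,U)\to[0,1]$ with integer breakpoints. We require
that $\rho_j$ vanishes outside $W_j$, that $\int\rho_j\leq p_j$, and that
$\sum_{j\in J}\rho_j(t)\leq m(t)$ for all $t$. Its value is
$\sum_{j\in J}\int\rho_j$. Put $Q=2H\Delta NU$.

\begin{Lem}\label{lem:frac}
Given an integer flow of value $F\geq1$ in $G_\sigma$, we can compute in
$N^{1+o(1)}$ time a fractional schedule of value at least
$\val(\sigma)+F/(2H\Delta)$. Its functions have $N^{1+o(1)}$ steps in total, and
their values are multiples of $1/Q$.
\end{Lem}
\begin{proof}
Flow enters the forest of vertices $g^-$ from the jobs, moves downward, and leaves
by arcs of type 4. We decompose it into paths from the bottom up. Each vertex
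passes to its parent a linked list of the outgoing amounts that have not yet been
assigned to a job. A vertex concatenates the lists of its children, appends the
amount on its own arc of type 4 (if any), and serves its incoming arcs of type 2
from the front of the list. Each assignment finishes a list entry or an incoming
arc. Thus the time and the number of assignments are linear in the size of
$G_\sigma$. Let $z^-(j,u)$ be the total amount sent from job $j$ to node $u$. The
forest of vertices $g^+$ is handled symmetrically and gives the amounts $z^+(j,u)$
sent from $u$ to $j$. We have the following facts.
\begin{itemize}
\item[(a)] If $z^-(j,u)>0$, then $u\subseteq\sigma_j$. If $z^+(j,u)>0$, then
$u\subseteq W_j\setminus\sigma_j$. This follows from $(*)$.
\item[(b)] $z^-(j,u)$ and $z^+(j,u)$ are at most $\Delta|u|$. Indeed, by $(*)$,
each of them passes through at most $\Delta$ arcs of capacity $|u|$.
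\item[(c)] $\sum_{j\in A}z^-(j,u)=\sum_{j\in A}z^+(j,u)$, by conservation at $u$.
\end{itemize}
For $j\in A$, define
\[
\hat\rho_j(t)=\mathbf{1}_{\sigma_j}(t)+\frac{1}{H\Delta}\sum_{u\ni t}
\frac{z^+(j,u)-z^-(j,u)}{|u|},
\]
where the sum is over the at most $H$ active nodes that contain $t$. By (a) and
(b), the second term lies in $[-1,0]$ if $j$ runs at $t$, lies in $[0,1]$ if $j$
waits at $t$, and is zero otherwise. So $\hat\rho_j$ takes values in $[0,1]$ and
vanishes outside $W_j$. By (c), $\sum_{j\in A}\hat\rho_j(t)=m(t)$. If a real job
$j$ sends $F_j$ units to the sink, then conservation at $j$ gives
$\int\hat\rho_j=|\sigma_j|+F_j/(H\Delta)\leq p_j$. Thus the functions of the real
jobs form a fractional schedule of value $\val(\sigma)+F/(H\Delta)$.

Each nonzero amount $z^\pm(j,u)$ adds at most two breakpoints, so there are
$N^{1+o(1)}$ steps. The value on one step is a sum of $O(\log N)$ fractions, and
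can be computed exactly in $\log^{O(1)}N$ time. Round it down to a multiple of
$1/Q$ to obtain $\rho_j$. All constraints still hold, and the total loss is at
most $NU/Q\leq F/(2H\Delta)$.
\end{proof}

The second stage rounds the rates along a binary tree over the jobs. It resembles
dependent rounding \cite{Sri}, with time taking the place of randomness.

\begin{Lem}\label{lem:round}
Let $K\geq N$. Suppose a fractional schedule has at most $K$ steps in total and
its values are multiples of $1/Q$. In $K^{1+o(1)}$ time we can compute an integral
schedule that has at least the same value and $O(K\log N)$ runs.
\end{Lem}
\begin{proof}
We first construct a schedule $\tau$, possibly not integral, with
$|\tau_j|=\int\rho_j$ for all $j$. Take a balanced binary tree whose leaves are
the real jobs. For a node $x$, let $R_x$ be the sum of the functions $\rho_j$
below $x$, and let $\mathcal P_x$ be the partition of $[0,U)$ by all their
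breakpoints. On each level of the tree these partitions have at most $K$ intervals
in total. From the top down, we construct step functions $M_x$ such that
\begin{equation}\label{eq:inv}
M_x(t)\in\{\lfloor R_x(t)\rfloor,\lfloor R_x(t)\rfloor+1\}\ \mbox{ for all $t$},
\qquad \int_IM_x=\int_IR_x\ \mbox{ for all $I\in\mathcal P_x$},
\end{equation}
and such that the function of an internal node is the sum of those of its
children. At the root, $M_x$ takes the larger value on an initial part of each
$I\in\mathcal P_x$, of the length required by (\ref{eq:inv}).

Let $x$ have children $x_1$ and $x_2$, and let $I\in\mathcal P_x$. On $I$ we have
$R_{x_l}=k_l+\phi_l$ for $l=1,2$, with constants $k_l\in\mathbb Z$ and
$\phi_l\in[0,1)$. There are two cases.
\begin{itemize}
\item If $\phi_1+\phi_2<1$, then $M_x=k_1+k_2+\mathbf 1_Z$ on $I$, for a set $Z$
with $|Z|=(\phi_1+\phi_2)|I|$. Cut $Z$ at one point into a left part $Z_1$ and a
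right part $Z_2$ with $|Z_l|=\phi_l|I|$. Put $M_{x_l}=k_l+\mathbf 1_{Z_l}$ on $I$.
\item If $\phi_1+\phi_2\geq1$, then $M_x=k_1+k_2+2-\mathbf 1_Z$ on $I$, with
$|Z|=(2-\phi_1-\phi_2)|I|$. Cut $Z$ at one point into parts with
$|Z_l|=(1-\phi_l)|I|$. Put $M_{x_l}=k_l+1-\mathbf 1_{Z_l}$ on $I$.
\end{itemize}
Since $\mathcal P_x$ refines $\mathcal P_{x_l}$, both children satisfy
(\ref{eq:inv}). By induction all cut points can be chosen as multiples of $1/Q$.
Apart from the cut points and the endpoints of the intervals $I$, each breakpoint
of $M_x$ goes to only one child, and no new breakpoint appears. So the two
children together have at most $4|\mathcal P_x|$ more breakpoints than $x$. The
leaves therefore have $O(K\log N)$ breakpoints, and the construction takes
$O(K\log^2N)$ time.

If $R_x$ is an integer on $I$, then (\ref{eq:inv}) forces $M_x=R_x$ on $I$. Hence
$M_x\leq\lceil R_x\rceil$ everywhere. At a leaf $j$, this shows that $M_j$ is the
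indicator function of a set $\tau_j\subseteq W_j$. At the root, it shows that at
most $m(t)$ of these sets contain $t$. So $\tau$ is the desired schedule.

It remains to make $\tau$ integral. Let $\tau'_j$ be the union of the slots
contained in $\tau_j$. Call a job $j$ and a slot $I$ a {\em mixed pair} if
$0<|\tau_j\cap I|<1$. In this case $I\subseteq W_j$ and $I$ contains an endpoint
of a run of $j$, so there are $O(K\log N)$ mixed pairs. Form a bipartite network
with an arc of capacity $1$ from $j$ to $I$ for each mixed pair. Job $j$ may
receive $p_j-|\tau'_j|$ units from the source. Slot $I$ may send to the sink the
number of machines that $\tau'$ leaves idle in $I$; one sweep finds these numbers.
All capacities are integers, and they may be truncated to the number of mixed
pairs. The amounts $|\tau_j\cap I|$ form a flow of value $\val(\tau)-\val(\tau')$.
Compute an integer maximum flow by \cite{BCK}, and add $I$ to $\tau'_j$ whenever
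the arc from $j$ to $I$ is used. The result is an integral schedule of value at
least $\val(\tau)$ with $O(K\log N)$ runs.
\end{proof}

\subsection{Reducing the Number of Runs}
\label{sub:compress}

The previous steps multiply the number of runs by $N^{o(1)}$. This growth must be
undone in every round. We do so by canceling cycles with dynamic trees, as is done
in flow rounding \cite{ST,KP}.

\begin{Lem}\label{lem:compress}
An integral padded schedule with $K>32N$ runs can be transformed in $O(K\log K)$
time into an integral padded schedule with at most $32N$ runs, without changing
any $|\sigma_j|$.
\end{Lem}
\begin{proof}
We describe a pass that takes $O(K\log K)$ time and removes at least $K/30$ runs.
Repeating it proves the lemma, since the costs decrease geometrically.

For each job, list the endpoints of its runs in increasing order. At each time
$t$, form as many disjoint pairs as possible of a run end and a run start at $t$.
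Call these pairs {\em handovers}. The two runs of a handover belong to different
jobs, because runs are maximal. Since the schedule is padded, the number of
unpaired endpoints at $t$ is the size of the jump of $m(\cdot)$ at $t$. So at most
$2N$ endpoints are unpaired, and there are at least $K-N$ handovers.

Two handovers {\em conflict} if they contain consecutive endpoints in the list of
some job. A handover conflicts with at most four others. Hence we can greedily
select at least $(K-N)/5$ handovers, no two of which conflict.

We now move the selected handovers and keep all other endpoints fixed. The two
endpoints of a handover move together. Neither may pass its predecessor or its
successor in its list, and neither may leave the closure of the window interval
that contains its run. These predecessors and successors are fixed. Thus each
selected handover $e$ may be shifted, independently of the others, by any amount
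$s_e$ in a closed range that contains $0$ and has integer ends. The lists stay
weakly increasing, and the runs stay inside their windows. The number of jobs that
run at each time is unchanged, because a start and an end always move together.

Regard $e$ as an arc from the job whose run ends to the job whose run starts.
Shifting $e$ adds $s_e$ to the running time of its tail and subtracts $s_e$ from
that of its head. So all $|\sigma_j|$ are preserved exactly when $s$ is a
circulation in this multigraph on $A$. Call $e$ {\em free} if $s_e$ is in the
interior of its range. Starting from $s=0$, examine the arcs one at a time, and
keep the examined free arcs in a forest. If a new free arc closes a cycle
(ignoring directions), push flow around this cycle until some arc reaches an end
of its range, and discard all arcs that are no longer free. With dynamic trees
\cite{ST} that store the remaining room of each arc in both directions, this takes
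$O(\log K)$ amortized time per arc. We obtain an integer circulation with fewer
than $N$ free arcs, and we apply its shifts.

Call an endpoint {\em repeated} if it now coincides with another endpoint in its
list. Each selected handover that is not free contains an endpoint that is
repeated or lies on the boundary of the window of its job. At most $2N$ endpoints
lie on such a boundary without being repeated. Hence at least $(K-N)/5-3N$
endpoints are repeated. From a group of $g\geq2$ equal endpoints in one list we
can delete $2\lfloor g/2\rfloor\geq2g/3$ without changing the set that the list
describes. The number of runs therefore falls by at least
\[
\frac13\Big(\frac{K-N}{5}-3N\Big)=\frac{K-16N}{15}\geq\frac{K}{30},
\]
as required.
\end{proof}

We can now state the whole algorithm. Start with the padded schedule in which
every dummy job runs throughout its window and no real job runs. In each round,
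build $G_\sigma$. If the source cannot reach the sink, stop and return $\sigma$
with the set $S$ of Lemma~\ref{lem:cut}. Otherwise apply Lemmas~\ref{lem:half},
\ref{lem:frac}, \ref{lem:round}, and \ref{lem:pad} in this order, followed by
Lemma~\ref{lem:compress} if there are more than $32N$ runs. A round takes
$N^{1+o(1)}$ time, and it ends with an integral padded schedule that has at most
$32N$ runs and a strictly larger value.

Let $V$ be the largest value of an integral schedule. By Lemmas~\ref{lem:route}
and \ref{lem:half}, the flow of a round has value at least $(V-\val(\sigma))/2$.
By Lemmas~\ref{lem:frac} and \ref{lem:round}, the round multiplies
$V-\val(\sigma)$ by at most $1-1/(4H\Delta)$. This difference is an integer and is
initially at most $NU$. So it is zero after
$O(H\Delta\log(NU))=N^{o(1)}\log U$ rounds. No further increase is possible then,
so the algorithm stops. Together with (\ref{eq:weak}), this proves the following
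theorem.

\begin{Theo}\label{theo:main}
For a general instance of size $N$, we can compute deterministically in
$N^{1+o(1)}\log U$ time an integral schedule $\sigma$ with $O(N)$ runs and a set
$S\subseteq J$ with $\val(\sigma)=\cut(S)$. In particular, $\sigma$ has the
maximum value among all schedules, and $S$ minimizes $\cut$.
\end{Theo}

If $\val(\sigma)=p(J)$, then $\sigma$ completes every job, and Lemma~\ref{lem:pad}
assigns it to the machines. Otherwise $p(S)>f(S)$. By scaling, we also recover the
classical criterion for rational data: all jobs can be completed if and only if
\begin{equation}\label{eq:hall}
p(S)\leq f(S)\qquad\mbox{for all $S\subseteq J$.}
\end{equation}
An instance of the decision version has size $N=n+m\leq2n$, which gives the next
result.

\begin{Theo}\label{theo:decision}
The decision version can be solved in $n^{1+o(1)}\log U$ time. The algorithm
returns either a schedule of $O(n)$ pieces that completes all jobs, or a set $S$
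with $p(S)>f(S)$.
\end{Theo}

Theorem~\ref{theo:main} also decides feasibility on machines with integer speeds
$U\geq s_1\geq\cdots\geq s_m\geq1$, where $p_j$ is the work of job $j$. It is
known \cite{Martel,FG} that such an instance is feasible if and only if
$p(S)\leq\int\sum_{l\leq\min\{m,n_S(t)\}}s_l\,dt$ for all $S\subseteq J$. With
$s_{m+1}=0$, the integrand equals $\sum_{l=1}^m(s_l-s_{l+1})\min\{l,n_S(t)\}$. If
there are $k$ distinct speeds, then $k$ of these coefficients are nonzero. For
each such $l$, take a copy of the time axis, stretch it by the factor
$s_l-s_{l+1}$, and give it $l$ machines. Place the copies one after another, and
let $W_j$ be the union of the copies of $[r_j,d_j)$. The criterion is then
(\ref{eq:hall}) for a general instance of size at most $2kn$ with data at most
$U^2$. So it can be tested in $(kn)^{1+o(1)}\log U$ time.

\section{The Optimization Version}
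\label{sec:optimization}

In this section we compute the smallest $L$, denoted by $L^*$, for which the
deadlines $d_j+L$ can be met. Let $L_0=\max_j(r_j+p_j-d_j)$. No $L<L_0$ is
feasible. The value $L=(n+1)U$ is feasible, since the jobs can be run one after
another from time $U$. A binary search suffices because of the next lemma; a
search of this kind was also used in \cite{LLLR}.

\begin{Lem}\label{lem:denominator}
$L^*$ is a fraction with denominator at most $n$.
\end{Lem}
\begin{proof}
For $L\geq L_0$, let $f_L$ be the function $f$ for the windows $[r_j,d_j+L)$. For
fixed $S$, the value $f_L(S)$ is continuous and nondecreasing in $L$, and it is an
integer when $L$ is. While $L$ stays between two consecutive integers, the order
of the points $r_j$ and $d_j+L$ is fixed. So $f_L(S)$ is linear there, with an
integer slope. The slope is at most $n$, since raising $L$ by $\varepsilon$ raises
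$\int n_S$ by at most $n\varepsilon$.

Let $L'$ be the least $L\geq L_0$ with $p(S)\leq f_L(S)$ for all $S$. Either
$L'=L_0$, or $L'$ solves $f_L(S)=p(S)$ for some $S$ on a piece of positive slope.
In both cases its denominator is at most $n$. It is feasible by (\ref{eq:hall}),
and no smaller value is feasible by (\ref{eq:weak}). Hence $L^*=L'$.
\end{proof}

We search among the multiples of $1/(2n^2)$ in $[L_0,(n+1)U]$. Each test scales
the data by $2n^2$ and applies Theorem~\ref{theo:decision}. After $O(\log(nU))$
tests we have an interval of length $1/(2n^2)$ that contains $L^*$. Distinct
fractions with denominators at most $n$ differ by at least $1/n^2$, so we find
$L^*$ by trying each of the $n$ denominators. One more call produces the schedule.
The least feasible number of machines is found even more simply, by a binary
search over $1,\ldots,n$.

\begin{Theo}
The problem $P\,|\,r_j,\mathrm{pmtn}\,|\,L_{\max}$ can be solved exactly in
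$n^{1+o(1)}\log^2U$ time. The least number of machines that meets the given
deadlines, if there is one, can be found in $n^{1+o(1)}\log U$ time.
\end{Theo}

\section{The Min-energy and Late Work Problems}
\label{sec:sum}

Both problems reduce to finding a chain of minimum cuts. We use the usual
divide-and-conquer scheme for such chains \cite{Fuj,GGT,Hoch}. What has to be
shown is that the subproblems on one level of the recursion have total size
$O(n)$.

Throughout this section, $f$ refers to the windows $[r_j,d_j)$ and $m$ machines.
It is monotone and submodular, since each integrand $\min\{m,n_S(t)\}$ is. For a
linear order of the jobs, the {\em priority pattern} selects at each time $t$ the
first $\min\{m,n_J(t)\}$ jobs whose windows contain $t$. It ignores processing
times. Each release time or deadline adds at most one job to the selection. So the
pattern has at most $2n$ runs, and a sweep computes it in $O(n\log n)$ time. If
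$X$ is a prefix of the order, then $f(X)$ is the total length of the runs of the
jobs in $X$.

Let $X\subset Y$ be two prefixes. Define a general instance $\mathcal I(X,Y)$
whose jobs are those of $Y\setminus X$, and which has one machine for each run of
these jobs in the pattern. At time $t$ it has
$\min\{m,n_Y(t)\}-\min\{m,n_X(t)\}$ machines. This number is $0$ if $n_X(t)\geq m$,
and it is $\min\{m-n_X(t),n_{Y\setminus X}(t)\}$ otherwise. Hence the function
$f_{X,Y}$ of this instance satisfies
\begin{equation}\label{eq:minor}
f_{X,Y}(Z)=f(X\cup Z)-f(X)\qquad\mbox{for all $Z\subseteq Y\setminus X$.}
\end{equation}
For pairs of prefixes whose differences $Y\setminus X$ are disjoint, these
instances have total size at most $3n$. Together they have at most $m$ machines at
any time.

\begin{Lem}\label{lem:chain}
For $\lambda=1,\ldots,\Lambda$, let $p_j(\lambda)$ be integers in $[0,U]$ that are
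nondecreasing in $\lambda$ and can be evaluated in constant time. Put
$c_\lambda(S)=f(S)+\sum_{j\notin S}p_j(\lambda)$. In
$n^{1+o(1)}\log U\log(\Lambda+1)$ time we can compute numbers
$\theta_j\in\{1,\ldots,\Lambda+1\}$ such that
$S_\lambda=\{j:\theta_j\leq\lambda\}$ minimizes $c_\lambda$ for every $\lambda$.
\end{Lem}
\begin{proof}
Submodularity and the monotonicity of $p_j(\cdot)$ give
\begin{equation}\label{eq:cross}
c_\lambda(S\cap S')+c_{\lambda'}(S\cup S')\leq c_\lambda(S)+c_{\lambda'}(S')
\qquad\mbox{for $\lambda<\lambda'$.}
\end{equation}
A recursive call receives sets $X\subseteq Y$ and a range $[\alpha,\beta]$, such
that for each $\lambda$ in the range some minimizer of $c_\lambda$ lies between
$X$ and $Y$. It gives the jobs of $Y\setminus X$ values in $[\alpha,\beta+1]$. The
first call has $X=\emptyset$, $Y=J$, and the range $[1,\Lambda]$.

If $X=Y$, there is nothing to do. If $\alpha=\beta+1$, set $\theta_j=\alpha$ for
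all $j\in Y\setminus X$. Otherwise let $\lambda$ be the middle value of the range,
and apply Theorem~\ref{theo:main} to $\mathcal I(X,Y)$ with the processing times
$p_j(\lambda)$. If it returns the set $Z$, then by (\ref{eq:minor}) the set
$S=X\cup Z$ minimizes $c_\lambda$ between $X$ and $Y$, and hence among all sets.
Recurse on $(X,S,[\alpha,\lambda-1])$ and on $(S,Y,[\lambda+1,\beta])$. By
(\ref{eq:cross}), a minimizer for a smaller parameter remains one when it is
intersected with $S$, and a minimizer for a larger parameter remains one when $S$
is added to it. So both calls are valid.

By induction, in every call the jobs of $X$ end up with $\theta_j\leq\alpha$ and
the jobs outside $Y$ with $\theta_j>\beta$. Thus $S_\lambda=S$ for the middle
value of a call, and $S_\lambda=X$ on the whole range of a call with $X=Y$. In
both cases $S_\lambda$ is a minimizer, and these cases cover every $\lambda$.

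The recursion has $O(\log(\Lambda+1))$ levels. On one level the sets $X$ and $Y$
form a chain and the differences $Y\setminus X$ are disjoint. So one order of the
jobs and one priority pattern serve the whole level, and its instances have total
size at most $3n$. Each level therefore takes $n^{1+o(1)}\log U$ time.
\end{proof}

We first solve the min-energy problem. Its connection with polymatroids is known
\cite{SSS17}, and we recall the argument. Suppose job $j$ runs for a total time
$x_j$. By convexity it uses energy at least $w_j\,g(x_j/w_j)$, where
$g(\xi)=\xi P(1/\xi)$, and equality holds at constant speed. The function $g$ is
convex and nonincreasing. Every schedule satisfies $x(S)\leq f(S)$ for all $S$.

By Fujishige's theorem on lexicographically optimal bases \cite{Fuj}, there is a
vector $x^*\geq0$ with $x^*(S)\leq f(S)$ for all $S$, such that equality holds for
every {\em level set} $\{j:\xi_j\leq\xi\}$, where $\xi_j=x^*_j/w_j$. Since $f$ is
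positive on nonempty sets, all $\xi_j$ are positive. Let $\gamma_j\leq0$ be the
right derivative of $g$ at $\xi_j$. It is nondecreasing in $\xi_j$, so the vector
$-\gamma$ is a nonnegative combination of the indicator vectors of level sets. For
the vector $x$ of any schedule that does all the work, we get
\[
\sum_jw_j\,g(x_j/w_j)-\sum_jw_j\,g(\xi_j)\geq\sum_j(-\gamma_j)(x^*_j-x_j)\geq0.
\]
So it is optimal to run each job $j$ at speed $1/\xi_j$ for $x^*_j$ time units.

\begin{Theo}
The min-energy problem can be solved exactly in $n^{1+o(1)}\log^2U$ time.
\end{Theo}
\begin{proof}
If $X\subset Y$ are consecutive level sets (the empty set included) and
$j\in Y\setminus X$, then $\xi_j=(f(Y)-f(X))/w(Y\setminus X)$. So $\xi_j$ has
denominator at most $nU$. Also $\xi_j\leq f(\{j\})\leq U$.

Let $D=2(nU)^2$. Stretch the time axis by $D$, and apply Lemma~\ref{lem:chain}
with $p_j(\lambda)=\lambda w_j$ and $\Lambda=DU$. All data are at most
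$(nU)^{O(1)}$. For every $S$,
\[
c_\lambda(S)=Df(S)+\lambda w(J\setminus S)
\geq\sum_{j\in S}w_jD\xi_j+\sum_{j\notin S}w_j\lambda
\geq\sum_{j\in J}w_j\min\{D\xi_j,\lambda\}.
\]
Both inequalities are tight for the level set $\{j:D\xi_j\leq\lambda\}$. Hence
every minimizer contains all jobs with $D\xi_j<\lambda$ and no job with
$D\xi_j>\lambda$. It follows that $\theta_j-1\leq D\xi_j\leq\theta_j$. An interval
of length $1/D$ contains at most one fraction with denominator at most $nU$, so
continued fractions recover each $\xi_j$ in $O(\log(nU))$ time.

Finally, order the jobs by $\xi_j$. For consecutive level sets $X\subset Y$,
consider $\mathcal I(X,Y)$ with the processing times $x^*_j$. For
$Z\subseteq Y\setminus X$ we have $x^*(Z)=x^*(X\cup Z)-f(X)\leq f_{X,Y}(Z)$, so
all its jobs can be completed. They share one value $\xi_j$. Scale the instance by
the denominator of this value and apply Theorem~\ref{theo:main}. The instances
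have total size at most $3n$, and their schedules together use at most $m$
machines at any time. Lemma~\ref{lem:pad} assigns the union to the machines.
\end{proof}

We now turn to the late work problem.

\begin{Theo}
The late work problem can be solved exactly in $n^{1+o(1)}\log U$ time.
\end{Theo}
\begin{proof}
Number the jobs so that $\omega_1\geq\cdots\geq\omega_n$. Let $p_j(\lambda)=p_j$
for $j\leq\lambda$, and $p_j(\lambda)=0$ otherwise. The amounts $x_j$ of every
schedule lie in the polymatroid
\[
\{x:\ 0\leq x\leq p,\ \ x(S)\leq f(S)\mbox{ for all }S\subseteq J\}.
\]
By Edmonds' results \cite{Edm}, the rank of $\{1,\ldots,\lambda\}$ in this
polymatroid is $\kappa_\lambda=\min_Sc_\lambda(S)$, and the greedy vector
$x_j=\kappa_j-\kappa_{j-1}$, with $\kappa_0=0$, belongs to it and maximizes
$\sum_j\omega_jx_j$. Apply Lemma~\ref{lem:chain} with $\Lambda=n$. Then
\[
\kappa_\lambda=f(S_\lambda)+\sum_{j:\ j\leq\lambda<\theta_j}p_j.
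\]
The sets $S_\lambda$ are nested, so one priority pattern gives all values
$f(S_\lambda)$, and one scan over $\lambda$ gives all the sums. The greedy vector
is integral and satisfies (\ref{eq:hall}). Hence Theorem~\ref{theo:main}, with the
processing times $x_j$, returns a schedule that attains it.
\end{proof}

\appendix
\section*{Appendix}

\section{The Proof of Lemma~\ref{lem:buckets}}
\label{app:buckets}

We use the following theorem of Guruswami, Umans, and Vadhan
\cite[Theorem 3.3]{GUV}. Let $a$, $b$, and $h$ be positive integers, and let $\Pi$
be an irreducible polynomial of degree $a$ over the finite field $\mathbb F_q$.
For a polynomial $\pi$ of degree less than $a$ over $\mathbb F_q$, put
$\pi_l=\pi^{h^l}\bmod\Pi$ and
\[
\Gamma(\pi)=\{(y,\pi_0(y),\ldots,\pi_{b-1}(y)):y\in\mathbb F_q\}
\subseteq\mathbb F_q^{\,b+1}.
\]
Then every set $S$ of at most $h^b$ such polynomials satisfies
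$|\Gamma(S)|\geq(q-(a-1)(h-1)b)\,|S|$, where
$\Gamma(S)=\bigcup_{\pi\in S}\Gamma(\pi)$.

\medskip
\begin{proof}
Let $a=\lceil\log_2(2N)\rceil$ and $h=2^{\lceil\sqrt a\rceil}$. Let $b$ be the
least positive integer with $h^b\geq\mu$. Then $b\leq\lceil\sqrt a\rceil\leq a$
and $h^{b-1}\leq\mu$. Let $q$ be the least power of two with $q\geq a^2h$, so that
$q-(a-1)(h-1)b\geq1$. Since $q^a\geq N$, we can identify the jobs of $A$ with
distinct polynomials of degree less than $a$. Take $B=\mathbb F_q^{\,b+1}$ and
\[
\Delta=(2a^2)^{\lceil\sqrt a\rceil+1}h^2=2^{O(\sqrt{\log N}\log\log N)}.
\]
Each job has $q\leq\Delta$ buckets, and $|B|\leq(2a^2h)^{b+1}\leq\Delta\mu$. The
characteristic is two, so the field and $\Pi$ can be constructed deterministically
in $\log^{O(1)}N$ time \cite{Shoup}. Each element of each $\Gamma(j)$ can also be
computed in that time.

Now let $y_j\in[0,1]$ with $\sum_jy_j\leq\mu$. For any $S\subseteq A$, apply the
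theorem to a subset of $S$ of size $\min\{|S|,\mu\}$. This gives
$|\Gamma(S)|\geq\min\{|S|,\mu\}\geq y(S)$. By the max-flow min-cut theorem, the
amounts $y_j$ can be sent to their buckets with at most $1$ in each bucket.
\end{proof}

\end{document}
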